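\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\acts}{\curvearrowright}
\newcommand{\CC}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\Sec}{\mathcal S}
\newcommand{\Lo}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\df}{def}
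\DeclareMathOperator{\rk}{rank}

\title{Fixed price for one-relator groups with large torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every word $w$ that is not a proper power and every sufficiently large $m$, we determine whether $\Gamma=\langle S\mid w^m\rangle$ has fixed price. It does exactly when it can be assembled from finite groups by amalgams and HNN extensions over cyclic subgroups. Otherwise, and in particular for generic $w$, its Bernoulli action has cost strictly greater than $1+\beta_1^{(2)}(\Gamma)=|S|-\frac1m$.
\end{abstract}

\maketitle

\section{Introduction}

A countable group has \emph{fixed price} if its free pmp actions all have the same cost. Gaboriau \cite{Ga00} asked whether this is always so. A counterexample, of cost one and containing a product $\mathbf F_{100}\times\Z$, was recently announced by OpenAI \cite{OAI}. The problem is now to decide which groups have the property, beginning with the classical families.

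\begin{question}\label{q:main}
Which one-relator groups have fixed price?
\end{question}

Poulin and Wr\'obel \cite[Theorem 1.2]{PW} showed that an infinite group $\Gamma=\langle S\mid w^m\rangle$, with $w$ not a proper power, satisfies
\begin{equation}\label{eq:PW}
\cost(\Gamma)=1+\beta_1^{(2)}(\Gamma)=|S|-\tfrac1m .
\end{equation}
They left fixed price open, observing that their cheap actions are in general not weakly contained in the Bernoulli action $\Gamma\acts[0,1]^\Gamma$ \cite[Remark 3.6]{PW}.

We answer Question \ref{q:main} for every $w$, once $m$ is large. Say that $w$ is \textbf{rigid} in a finitely generated noncyclic free group $H\ni w$ if $H$ has no nontrivial splitting, as an amalgam or HNN extension over a trivial or infinite cyclic group, in which $w$ is conjugate into a vertex group.

\begin{thm}\label{thm:main}
Let $F$ be free on a finite set $S$ with $|S|\ge2$, and let $1\ne w\in F$ not be a proper power. There is $m_0$ such that for all $m\ge m_0$ the following are equivalent for $\Gamma=\langle S\mid w^m\rangle$.
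\begin{enumerate}
\item $\Gamma$ has fixed price.
\item The Bernoulli action of $\Gamma$ has cost $1+\beta_1^{(2)}(\Gamma)$.
\item $w$ is not rigid in any subgroup of $F$.
\item $\Gamma$ is obtained from finite groups by finitely many amalgams and HNN extensions over (finite or infinite) cyclic subgroups.
\end{enumerate}
\end{thm}

That (4) implies (1) is due to Gaboriau. The theorem says that for these groups there is no other source of fixed price. Its core is Theorem \ref{thm:rigid}, a strict lower bound for the cost of the Bernoulli action when $w$ is rigid in $F$. Rigidity is the typical case.

\begin{cor}\label{cor:generic}
Let $|S|\ge2$ and let $w$ be cyclically reduced, not a proper power, and contain every reduced word of length three. For all large $m$, no finite index subgroup of $\langle S\mid w^m\rangle$ has fixed price. In particular, there are one-relator groups on any finite number $|S|\ge 2$ of generators, and torsion-free hyperbolic groups, without fixed price.
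\end{cor}

A random cyclically reduced word satisfies this hypothesis with probability tending to one as its length grows. We do not settle Question \ref{q:main} for small $m$, and in particular not for torsion-free one-relator groups; see Remark \ref{rmk:small}.

\subsection{Methods of bounding cost from below}
The usual lower bound is $1+\beta_1^{(2)}(\Gamma)$ \cite{Ga02}, which does not depend on the action. The argument of \cite{OAI} passes to finite permutation models and shortens a labelled graph with very few cycles. It shows that a cost is bounded away from $1$. Our groups have $\beta_1^{(2)}>0$, so the graphings that we must rule out are not small in any sense.

We therefore dualize. A graphing of cost close to $1+\beta_1^{(2)}(\Gamma)$ gives a small generating family for $D=H^2(\Gamma;\CC\Gamma)$, but only stably, that is, after a free module is added. Our main tool, Theorem \ref{thm:fold}, turns this stable information into a sparse set of edges that carries many relations of $D$. It holds for every action. Its proof is a linear version of Stallings folding \cite{St}, carried out with sheaves on graphs in the sense of Friedman \cite{Fr} and controlled by von Neumann dimension. The positive systems of \cite{PW}, introduced there for upper bounds on cost, supply the injectivity statement on which this control rests. Our top edges play the role that they do in \cite{HW,LW}, and Lemma \ref{lem:closure} is in the spirit of the perimeter method \cite{MW}.

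The Bernoulli action enters only at the end, through the fact that its sparse subsets are nearly hyperfinite. Pete and Rokob \cite{PR} had suggested that this fact might obstruct sparse connected percolation on hyperbolic groups.

\section{Preliminaries}

\subsection{Cost and dimension}
Let $\Gamma=\langle S\mid w^m\rangle$ and $k=|S|\ge 2$. The Cayley graph $\G$ has edges $(\gamma,\gamma s)$, and $\Gamma$ acts on the left. Fix a free pmp action $\Gamma\acts(X,\mu)$. An object $A$ is \textbf{equivariant} if it is a Borel function of $\omega\in X$ with $A(\gamma\omega)=\gamma A(\omega)$. The \textbf{density} of an equivariant family is the mean number of its members per vertex of $\G$. The \textbf{cost} $\mathcal C(\Gamma\acts X)$ is the infimum of the edge densities of equivariant connected graphs with vertex set $\Gamma$.

\begin{thm}[{\cite[IV.15, IV.25]{Ga00}}]\label{thm:Ga}
Let $A,B$ be finitely generated and let $E$ be cyclic. For any free pmp action of $A*_EB$, respectively $A*_E$, the costs of the restricted actions satisfy
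\[
\mathcal C(A*_EB)=\mathcal C(A)+\mathcal C(B)-\mathcal C(E),\qquad \mathcal C(A*_E)=\mathcal C(A)+1-\mathcal C(E).
\]
Every free pmp action of a finite or cyclic group $E$ has cost $1-1/|E|$.
\end{thm}

A \textbf{field} $V$ is an equivariant family of finite-dimensional Hilbert spaces $V_p$ of bounded dimension, where $p$ runs over the vertices, the edges, or the cells defined below. Its dimension $\dim V$ is the mean of $\sum_p\dim V_p$ per vertex. The direct integral $\ell^2V$ of the spaces $\bigoplus_pV_p$ has von Neumann dimension $\dim V$. We use the standard properties of this dimension \cite{Ga02}. It is faithful, it satisfies rank--nullity for bounded equivariant operators, and it is unchanged on pulling back to a pmp extension of $X$.

\subsection{Sparse sets}
Call a free pmp action \textbf{thin} if for every $\delta>0$ there is $\eta_0>0$ with the following property. If $A\subseteq\Gamma$ is equivariant of density $\eta\le\eta_0$, then over some extension there is an equivariant partition of $\Gamma$ into finite sets for which the points of $A$ with a neighbour in another class have density at most $\delta\eta$.

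Stronger forms of the next statement are known for Bernoulli actions of exact groups: see Fr\k{a}czyk \cite{Fra}, and also \cite{CI,CHV,JMPW}. We include a short proof, using F\"ollmer's drift \cite{Fo} and the standard correlated sampling trick.

\begin{prop}\label{prop:thin}
The Bernoulli action is thin, and so is its product with any finite action.
\end{prop}

\begin{proof}
Realize the action on independent Brownian motions $B=(B^\gamma_t)_{\gamma\in\Gamma,\,t\le1}$. Let $A$ have density $\eta>0$. Put $\lambda=1/4k$, $\kappa=\sum_\gamma\lambda^{|\gamma|}\le2$ and
\[
f_x=(\kappa\eta)^{-1}\sum_{\gamma\in A}\lambda^{d(x,\gamma)}\qquad(x\in\Gamma).
\]
Each $f_x$ is a positive probability density, and $\lambda\le f_1/f_s\le\lambda^{-1}$ for $s\in S^{\pm1}$. By martingale representation there are predictable $\ell^2(\Gamma)$-valued processes $u_x$, equivariant in $x$, with
\[
M^x_t:=\mathbf E[f_x\mid\mathcal F_t]=\exp\Big(\int_0^tu_x\cdot dB-\tfrac12\int_0^t|u_x|^2\Big).
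\]
Write $\|u\|^2=\int_0^1|u|^2$. Under $\nu=f_1\mu$, Girsanov's theorem makes $W=B-\int u_1$ a family of independent Brownian motions, and
\[
\log M^1_t=\int_0^tu_1\cdot dW+\tfrac12\int_0^t|u_1|^2,\qquad
\log\frac{M^1_t}{M^s_t}=\int_0^t(u_1-u_s)\cdot dW+\tfrac12\int_0^t|u_1-u_s|^2 .
\]
Stopping the second identity and taking expectations gives $\mathbf E_\nu\|u_1-u_s\|^2\le2\log4k$. Let $L=\log(1/2\eta)$, which is large when $\eta$ is small. The first identity and Chebyshev's inequality give $\nu(\log f_1\ge L,\ \|u_1\|^2\le L)\le4/L$. On $\{1\in A\}$ we have $\log f_1\ge L$, so that $\mu(\,\cdot\mid1\in A)\le2\nu$. Given $1\in A$, we therefore have with probability $1-O(L^{-1/2})$ that
\[
\|u_1\|^2>L\quad\text{and}\quad\|u_1-u_s\|^2\le L^{1/2}\ \text{ for all }s\in S^{\pm1}.
\]
On this event the probability vectors $p_x(\gamma)=\|u_x^\gamma\|^2/\|u_x\|^2$ satisfy $\|p_1-p_s\|_1\le4L^{-1/4}$. (If $u_x=0$, let $p_x$ be the point mass at $x$.)

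Take further independent exponential variables $\xi_\gamma$, and let $c(x)$ minimize $\xi_\gamma/p_x(\gamma)$. Given $B$, the probability that $c(1)=c(s)=\gamma$ is at least $\min(p_1,p_s)(\gamma)/\|\max(p_1,p_s)\|_1$. So $c(1)\ne c(s)$ with probability at most $\|p_1-p_s\|_1$. The fibres of $c$ are finite by mass transport, and they form the required partition.

For the product with a finite $\Gamma$-set $Y$, apply this to $\bigcup_{y\in Y}A(\omega,y)$.
\end{proof}

\subsection{Cells and orders}
Let $w$ be cyclically reduced of length $\ell$ and not a proper power, and let $m\ge12$. A \textbf{line} is a translate of the oriented axis of $w$ in the Cayley tree $\T$ of $F$. Every vertex lies on $\ell$ lines, and by periodicity two lines sharing $\ell$ edges are equal. A \textbf{cell} is the image of a line in $\G$. We use two classical facts.
\begin{itemize}
\item (Weinbaum \cite{We}) In a one-relator group, no nonempty proper subword of the cyclically reduced relator is trivial.
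\item (Newman \cite{Ne}) Every nontrivial reduced closed path in $\G$ has a subpath with more than $(m-1)\ell$ edges on a single cell.
\end{itemize}
So cells are embedded cycles of length $m\ell$. They correspond to the cosets $\gamma\langle w\rangle$ and have density $1/m$. The girth of $\G$ exceeds $(m-1)\ell$, and hence
\begin{equation}\label{eq:pieces}
\text{a cell containing both ends of an arc of a cell $\sigma$ of length between $\ell$ and $4\ell+1$ equals $\sigma$.}
\end{equation}
Indeed, the shorter path joining the two ends in that cell must coincide with the arc.

The quotient $\pi:\Gamma\to\langle S\mid w\rangle$ is locally indicable, and so has a Conradian order \cite{Br,Ho}. We use the left-invariant order with its positive cone. The \textbf{height} of the cell $\gamma\langle w\rangle$ is $\pi(\gamma)$. The cells through $x$ are the $xp^{-1}\langle w\rangle$, where $p$ is a prefix of $w$ of length less than $\ell$. Their heights are distinct by Weinbaum's theorem, and the highest corresponds to a prefix $p_0$ that does not depend on $x$.

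Call the $m$ vertices $\gamma w^jp_0$ the \textbf{top vertices} of $\sigma=\gamma\langle w\rangle$, and the edges of $\sigma$ leaving them its \textbf{top edges}. A \textbf{descending chain} is an infinite sequence of cells in which $\sigma_{i+1}\ne\sigma_i$ contains a top edge of $\sigma_i$.

\begin{prop}[Essentially in \cite{PW}]\label{prop:seeds}
For every $\theta>0$ there is, over some pmp action of $\Gamma$, an equivariant set of cells of density less than $\theta$ that meets every descending chain.
\end{prop}

\begin{proof}
The finite set $P=\{pp_0^{-1}w^{-j}:p\ne p_0,\ 0\le j<m\}$ has positive image under $\pi$. By \cite[Propositions 2.1 and 3.2, Lemma 3.3]{PW}, there are a pmp action on a space $Y$ and a set $B\subseteq Y$ of measure less than $\theta$ such that, for almost every $y$ and every sequence $g_1,g_2,\dots$ in $P$, some $g_i\cdots g_1y$ lies in $B$. The cells of a descending chain have representatives $\gamma_i$ with $\gamma_{i+1}^{-1}\in P\gamma_i^{-1}$. So we may take the cells $\gamma\langle w\rangle$ with $\gamma^{-1}y\in B$.
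\end{proof}

\subsection{Rigid words}
The \textbf{decomposition space} is obtained from $\partial\T$ by identifying the two ends $\sigma^\pm$ of each line $\sigma$.

\begin{thm}[Cashen \cite{Ca}]\label{thm:Ca}
If $w$ is rigid in $F$, then the decomposition space is connected, and remains so when one or two points are removed.
\end{thm}

Cashen's relative JSJ theorem has one other outcome when there is no splitting, namely that $w$ is the boundary of a compact surface. This does not occur here. A surface with one boundary component and noncyclic fundamental group contains a two-sided nonseparating curve, which gives a splitting. We use the theorem in the following form.
\begin{itemize}
\item[(R)] Let $\xi^\pm\in\partial\T$ and let $f$ be locally constant on $\partial\T-\{\xi^\pm\}$. If $f(\sigma^+)=f(\sigma^-)$ for every line with no end in $\{\xi^\pm\}$, then $f$ is constant.
\end{itemize}

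\section{Sheaves and folding}\label{sec:fold}

In this section $w$ is rigid in $F$. The letter $C$ denotes constants that depend only on $S$ and $w$, and $m$ is large compared with them.

Here is the plan. We present $D$ by a fixed sheaf $\D$ on $\G$. A cheap graphing embeds $\D$ in a sheaf $\V$ that folds to zero, and we stop folding when a small part of $\D$ has been killed. The size of $\V$ is not under our control, so all errors must be bounded independently of it. The dangerous errors come from loops around cells that have been killed on a long arc, but not everywhere. We kill each loop as soon as it is touched. A long dead arc can then be charged to short cycles, which are few for reasons of dimension. This last estimate is itself spoiled by long dead arcs, but only with a factor $1/m$, and so the estimates close up.

\begin{definition}
A \textbf{sheaf} $\V$ on a graph consists of vector spaces $\V_x$, $\V_e$ at the vertices and edges, with linear maps $\V_e\to\V_x$ for $x\in e$. Write $\V_0$ and $\V_1$ for the families of vertex and edge spaces. The \textbf{boundary} $\partial v$ of $v\in\V_e$ is its image at the terminus of $e$ minus its image at the origin. The cokernel of $\partial$ on finite chains is $H_0(\V)$, and $\V$ is \textbf{null} if $H_0(\V)=0$.

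A \textbf{section} over a path or a cell is a family $s_e\in\V_e$ in which consecutive terms have the same image $s_x$ at their common vertex. A section $s$ over a cell determines a cycle $[s]=\sum\pm s_e$.
\end{definition}

For a locally constant function $f$ on $\partial\T$ put $df=\sum_\sigma(f(\sigma^+)-f(\sigma^-))\sigma$, a finite sum of lines. Let $D_F$ be the quotient of $\CC[\text{lines}]$ by all such $df$. These relations are spanned by the signed sums of the lines through single edges. Let $\D_x\subseteq D_F$ be spanned by the lines through $x$, and let $\D_e=\D_x\cap\D_y$ for $e=(x,y)$. This is a sheaf on $\T$ with injective maps and spaces of dimension at most $\ell$.

Summation identifies $H_0(\T;\D)$ with $D_F$; the inverse sends a line to its class at any of its vertices. The sheaf descends to $\G$, and
\[
D:=H_0(\G;\D)=\CC[\text{cells}]\big/\partial^*\CC[\text{edges}],
\]
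where $\partial^*$ is the transpose of the cellular boundary. Each cell $\sigma$ carries the section $\one_\sigma$ given by its own class, which is nowhere zero by (R).

For a path $\alpha$ with more than $2r$ edges, $\alpha^\circ$ is obtained by deleting $r$ edges at each end.

\begin{lemma}\label{lem:long}
There is $r$, independent of $m$, with the following property. If $s$ is a nonzero section of $\D$ over a reduced path $\alpha$ with more than $2r$ edges, then $\alpha^\circ$ runs along one cell $\sigma$, and $s$ is a multiple of $\one_\sigma$ on $\alpha^\circ$. If $\alpha$ lies on a cell, then $\sigma$ is that cell.
\end{lemma}

\begin{proof}
Work in $\T$, where a section over $\alpha$ is an element of $\bigcap_{x\in\alpha}\D_x$. First let $(x_n)_{n\in\Z}$ be a geodesic with ends $\xi^\pm$, and let $v\in\bigcap_n\D_{x_n}$. Represent $v$ by a combination $a_n$ of lines through $x_n$, and write $a_n-a_{n+1}=df_n$. By (R), $d$ is injective modulo constants. So up to translation the $f_n$ lie in finitely many finite-dimensional spaces, and each is constant on the branches outside a ball of fixed radius about $x_n$.

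Normalize so that $f_n(\xi^-)=0$ for $n\ge0$ and $f_n(\xi^+)=0$ for $n<0$. Then $f^+=\sum_{n\ge0}f_n$ is a locally finite sum away from $\xi^+$, and $f^-=\sum_{n<0}f_n$ is a locally finite sum away from $\xi^-$. Telescoping gives
\[
f^\pm(\sigma^+)-f^\pm(\sigma^-)=\pm a_0(\sigma)\qquad\text{if $\sigma$ has no end at $\xi^\pm$, respectively.}
\]
By (R), $f^++f^-$ is constant. Hence $f^+$ extends to a locally constant function $f$ on $\partial\T$, and $a_0-df$ involves only lines that end at both $\xi^+$ and $\xi^-$. So $v=0$ unless the geodesic is a line $\sigma$, in which case $v\in\CC\sigma$.

The spaces $\bigcap_{|n|\le j}\D_{x_n}$ stabilize as $j$ grows, and the geodesics through a vertex form a compact space. So there is $r\ge\ell$ such that for every geodesic $(x_n)_{|n|\le r}$, the intersection $\bigcap_n\D_{x_n}$ is either zero or spanned by a line containing $x_{-\ell},\dots,x_\ell$. Apply this at each vertex of $\alpha^\circ$. The conclusions follow because lines sharing $\ell$ edges are equal.
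\end{proof}

\begin{lemma}\label{lem:sep}
Let $\rho=10(m\ell+2r)$. If the points of a finite set $Q\subseteq\Gamma$ are at mutual distances greater than $\rho$, then $\bigoplus_{x\in Q}\D_x\to D$ is injective.
\end{lemma}

\begin{proof}
Otherwise choose a relation $\partial y=\sum_{x\in Q}v_x$, with $Q$ such a set of size $q\ge1$ and all $v_x\neq0$, whose support $Y$ has as few edges as possible. The graph $Y$ is connected and its leaves lie in $Q$. Let $b$ be its first Betti number. Call a vertex \emph{special} if it lies in $Q$ or has degree at least three in $Y$. The number of special vertices is $n\le2q+2b$.

Let $\Theta$ be the set of cells that have a path with more than $(m-1)\ell$ edges in $Y$. By Newman's theorem, deleting two opposite edges of each of these cells from $Y$ leaves a forest. So $b\le2|\Theta|$.

Suppose that for some $\sigma\in\Theta$ this path has a subpath with $2r+2\ell$ edges and no special interior vertex. By Lemma \ref{lem:long}, $y$ agrees with a multiple of $[\one_\sigma]$ on $2\ell$ edges. Subtracting this multiple removes at least $2\ell$ edges from $Y$ and adds fewer than $\ell$, contrary to minimality. So each $\sigma\in\Theta$ has at least $m/C$ special vertices. A vertex lies on $\ell$ cells, so $b\le Cn/m\le n/8$. It follows that $n\le3q$ and $b\le3q/8$.

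If $q=1$, then $Y$ is a tree with an edge and at most one leaf, which is absurd. If $q\ge2$, then $Y$ has at least $q\rho/2$ edges. But $Y$ is a union of $n+b-1\le4q$ arcs between special vertices, and each has at most $m\ell+2r$ edges by Lemma \ref{lem:long}. This contradicts the choice of $\rho$.
\end{proof}

For the rest of the section, fix a free pmp action and $\varepsilon>0$ with
\begin{equation}\label{eq:cheap}
\mathcal C(\Gamma\acts X)<k-\tfrac1m+\varepsilon .
\end{equation}
Sheaves on $\G$ are now equivariant. An equivariant object has \textbf{finite type} if, up to translation, its local data take finitely many values.

\begin{prop}\label{prop:V}
There are a sheaf $\V\supseteq\D$ and a field $\Lo=(\Lo_\sigma)$ of sections of $\V$ over the cells, both of finite type, such that:
\begin{enumerate}
\item $\Lo_\sigma\to\V_e/\D_e$ is injective for every edge $e$ of $\sigma$;
\item $\dim(\V/\D)_1-\dim(\V/\D)_0<\dim\Lo+\varepsilon$;
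\item for some $n_0$, every vertex vector of the pullback of $\V$ to $\T$ is the boundary of a chain supported within distance $n_0$ of that vertex. In particular $\V$ is null.
\end{enumerate}
\end{prop}

\begin{proof}
Take an equivariant connected graph of density less than $k-\frac1m+\varepsilon$. Keep its edges of length at most $n$, and add the edges of $\G$ whose ends are not joined by at most $n$ kept edges. For large $n$ the resulting graph $\Phi$ obeys the same density bound.

Let $E=\CC[\Phi]\oplus\CC[\text{cells}]$ and $K=\CC[\text{edges of }\G]$. Replacing edges of $\Phi$ by paths and cells by their boundaries defines $a:E\to K$. Cell boundaries span the cycles of $\G$, so $a$ has an equivariant right inverse $b$ of finite type. The transposes satisfy $b^*a^*=1$. The map
\[
E\to D\oplus K,\qquad(u,z)\mapsto\big(z\bmod\partial^*K,\ b^*(u,z)\big)
\]
is onto, since it sends $(0,z)+a^*(c-b^*(0,z))$ to $(z\bmod\partial^*K,\ c)$. The basis of $E$ thus gives an equivariant spanning family for $D\oplus K$, of finite type and of density less than $k+\varepsilon$. Up to translation, finitely many formulas express the cells and edges in terms of it.

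Index this family by vertices, using a Borel choice of base vertex on each cell, and lift it to an $F$-equivariant family in $M=D_F\oplus\CC[\text{edges of }\T]$. The space $D\oplus K$ is the space of coinvariants of $\ncl{w^m}$ in $M$. So each formula holds in $M$ up to finitely many terms $(w_\sigma^m-1)v$, where $v\in M$ and $w_\sigma$ generates the stabilizer of a line $\sigma$. Thus $M$ is spanned by the lifted family and finitely many $F$-orbits of such terms, again by means of finitely many formulas.

Start with the direct sum of $\D$ and the sheaf that is $\CC^k$ at vertices and zero at edges. Its pullback to $\T$ has $H_0=M$. Enlarge it by equivariant families of the following operations, each applied to a vector $v$ at a vertex $x$.
\begin{itemize}
\item \emph{Transport.} Add a new vector at a neighbour of $x$, and a new edge vector mapping to it and to $v$. This does not change $H_0$ on $\T$.
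\item \emph{Relation.} Add a new edge vector with images $v$ and $0$. This imposes $v=0$.
\item \emph{Loop.} Given a cell $\sigma\ni x$, add new vectors at its edges and its other vertices, forming a section with value $v$ at $x$. On $\T$ this imposes $(w_\sigma^m-1)v=0$.
\end{itemize}
By transport, any element of $M$ can be represented by a single vector at any chosen vertex. Impose the lifted family by relations and the remaining terms by loops. Let $\V$ be the result, and let $\Lo$ be spanned by the loops. Then (1) and (3) hold. The left side of (2) starts at $-k$, is unchanged by transport, and increases by the densities of the relations and of the loops. This gives (2).
\end{proof}

Put $\Sec_\sigma=\CC\one_\sigma\oplus\Lo_\sigma$. For a subsheaf $W\subseteq\V$ and an arc $\alpha$ of $\sigma$, define
\[
\Sec_\sigma(W,\alpha)=\{s\in\Sec_\sigma:s_e\in W_e\text{ for all edges $e$ of }\alpha\},\qquad \Sec_\sigma(W)=\Sec_\sigma(W,\sigma).
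\]
Set $R=4\ell+1$. A subsheaf $W\supseteq\D$ is \textbf{closed} if every $s\in\Sec_\sigma$ that lies in $W$ at both ends of an arc of $\sigma$ with at most $R$ edges lies in $W$ on that arc. Subsheaves may be defined over extensions of $X$ unless we say otherwise.

\begin{lemma}\label{lem:tri}
Let $W$ be closed or equal to $\D$. If $s\in\ell^2\Sec$ and $[s]:=\sum_\sigma[s_\sigma]$ lies in $\ell^2W_1$, then $s\in\ell^2\Sec(W)$.
\end{lemma}

\begin{proof}
A section in $\Sec_\sigma$ that lies in $W$ on all top edges of $\sigma$ belongs to $\Sec_\sigma(W)$. For $W=\D$ this is Proposition \ref{prop:V}(1). For closed $W$ it holds because consecutive top vertices are $\ell$ apart.

Let $\mathcal K$ be the module of all $s\perp\ell^2\Sec(W)$ with $[s]\in\ell^2W_1$. If $s\in\mathcal K$ and $s_\sigma\neq0$, then $s_\sigma$ is not in $W$ at some top edge. So $s_\tau\ne0$ for another cell $\tau$ through that edge. The support of a nonzero $s$ therefore contains a descending chain. Over the product of $X$ with the action from Proposition \ref{prop:seeds}, restriction to a set of cells of density less than $\theta$ is thus injective on $\mathcal K$. As $\theta$ is arbitrary and the $\Sec_\sigma$ have bounded dimension, $\mathcal K=0$.
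\end{proof}

For $W\supseteq\D$ define
\[
\df(W)=\dim(W/\D)_1-\dim(W/\D)_0-\dim\big(\Lo\cap\Sec(W)\big).
\]

\begin{lemma}\label{lem:def}
If $W$ is closed, then $\df(W)\le\varepsilon$. If $Z\subseteq\V$ is null, then $\df(Z+\D)\ge0$.
\end{lemma}

\begin{proof}
Let $c(W)$ be the dimension of the module of $\ell^2$-cycles of $W/\D$. Then $c(W)\ge\dim(W/\D)_1-\dim(W/\D)_0$. Equality holds if $W/\D$ is null, since $\partial$ then has dense range. In particular
\begin{equation}\label{eq:cycles}
c(\V)<\dim\Lo+\varepsilon .
\end{equation}
Let $W$ be closed, and reduce the cycles of $\V/\D$ modulo $W$. The kernel has dimension $c(W)$. By Lemma \ref{lem:tri}, the rank is at least $\dim\Lo-\dim(\Lo\cap\Sec(W))$. With \eqref{eq:cycles} this proves the first claim.

If $Z$ is null, so is $(Z+\D)/\D$. By Lemma \ref{lem:tri} for $\D$, the module $\ell^2(\Lo\cap\Sec(Z+\D))$ injects into its cycles. This proves the second claim.
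\end{proof}

Let $\overline Z$ be the smallest closed subsheaf containing $Z+\D$. We keep track of four quantities:
\begin{align*}
a(Z)&=\dim(Z\cap\D)_0, & \nu(Z)&=\dim\ \Sec(\overline Z)\big/\big(\Sec(Z)+\CC\one\big),\\
h(Z)&=\dim\ \overline Z_1\big/(Z+\D)_1, & \Lambda_n(Z)&=\dim\bigoplus_{|\alpha|=n}\Sec(Z,\alpha)\big/\Sec(Z).
\end{align*}
In the last, the sum at a cell $\sigma$ runs over its $m\ell$ arcs with $n$ edges.

\begin{lemma}\label{lem:closure}
If $Z$ is null, then
\[
h(Z)\le R\big(\varepsilon+\nu(Z)\big)\qquad\text{and}\qquad m\,\nu(Z)\le C\big(\varepsilon+a(Z)+\Lambda_R(Z)\big).
\]
\end{lemma}

\begin{proof}
Colour the arcs with at most $R$ edges equivariantly, with finitely many colours, so that arcs of one colour are disjoint. Starting from $Z+\D$, run through the colours repeatedly. On each arc of the current colour where closedness fails, adjoin the values of one offending section. Every space stabilizes, and the limit is $\overline Z$.

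Consider one such addition. The two end values are old, and a new vertex value forces both adjacent edge values to be new. So it adds at most $R$ edge dimensions, and at least one more edge dimension than vertex dimensions. Lemma \ref{lem:def} now gives
\[
h(Z)/R\le\df(\overline Z)-\df(Z+\D)+\nu(Z)\le\varepsilon+\nu(Z).
\]

Next let $\A=Z\cap\D$, let $\alpha$ be an arc of $\sigma$ with $R+2r$ edges, and let $s\in\Sec_\sigma(Z+\D,\alpha)$. Modulo $Z$, $s$ is a section of $\D/\A$ over $\alpha$, and such sections form a space of dimension at most $C$. If $\A$ vanishes on $\alpha$, then Lemma \ref{lem:long} gives $s\in\Sec_\sigma(Z,\alpha^\circ)+\CC\one_\sigma$. Therefore, in all cases,
\[
\dim\frac{\Sec_\sigma(\overline Z)}{\Sec_\sigma(Z)+\CC\one_\sigma}
\le\dim\frac{\Sec_\sigma(Z,\alpha^\circ)}{\Sec_\sigma(Z)}+C\sum_{x\in\alpha}\dim\A_x+\sum_{e\in\alpha}\dim\frac{\overline Z_e}{Z_e+\D_e}.
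\]
Sum over the $m\ell$ choices of $\alpha$ and take densities. A vertex or edge lies on at most $C$ of these arcs, so
\[
m\ell\,\nu(Z)\le\Lambda_R(Z)+Ca(Z)+Ch(Z).
\]
Insert the bound on $h(Z)$. Since $m$ is large, the resulting term $C\nu(Z)$ is absorbed on the left.
\end{proof}

We now define folding. A \textbf{site} is an edge or a cell. Given a subsheaf $Z$ and an equivariant set $J$ of sites, let $Z^J$ be the subsheaf generated by $Z$ and by
\begin{itemize}
\item for each edge $e\in J$, all $v\in\V_e$ whose image at some end of $e$ lies in $Z$;
\item for each cell $\sigma\in J$, all values of all $s\in\Sec_\sigma$ that lie in $Z$ at some vertex of $\sigma$.
\end{itemize}
Each generator at a vertex is homologous in $Z^J$ to a vector of $Z$. So if $Z$ is null, then $Z^J$ is null. The space of $Z^J$ at a vertex or edge depends on $J$ only through the sites containing that vertex or edge.

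\begin{lemma}\label{lem:round}
Let $I$ be obtained from $J$ by keeping each site independently with probability $\frac12$. For $2\ell<n\le R$,
\[
\Lambda_n(Z^J)\le\Lambda_{n-2\ell}(Z)+Ca(Z^J)+Ch(Z^I).
\]
If $J$ consists of all sites, the first term on the right may be omitted.
\end{lemma}

\begin{proof}
Let $\beta$ be an arc of $\sigma$ with $n$ edges and ends $x,y$. Let $\alpha$ be obtained from it by deleting $\ell$ edges at each end. Consider the event that
\begin{itemize}
\item every site of $J$ containing $x$ or $y$ is in $I$, and
\item no site other than $\sigma$ that contains an edge of $\alpha$ is in $I$.
\end{itemize}
By \eqref{eq:pieces} the two conditions concern disjoint sets of at most $C$ sites. So the event has probability at least $2^{-C}$. Suppose that it occurs.

Let $s\in\Sec_\sigma(Z^J,\beta)$. The sheaves $Z^I$ and $Z^J$ agree at $x$ and $y$, so $s$ lies in $\overline{Z^I}$ on $\beta$. Moreover $Z^J\cap(Z^I+\D)=Z^I+\A$, where $\A=Z^J\cap\D$. Hence those $s$ that lie in $Z^I$ on $\alpha$ form a subspace of $\Sec_\sigma(Z^J,\beta)$ of codimension at most
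\[
t=\sum_{e\in\alpha}\Big(\dim\A_e+\dim\ \overline{Z^I}_e\big/(Z^I_e+\D_e)\Big).
\]
Let $s$ belong to this subspace. If $\sigma\notin J$, then $Z^I_e=Z_e$ on $\alpha$, and so $s\in\Sec_\sigma(Z,\alpha)$. If $\sigma\in J$, pick an edge $e$ of $\alpha$. There is a combination $s'$ of the sections adjoined at $\sigma$ with $(s-s')_e\in Z_e$. Then $s-s'$ is itself adjoined at $\sigma$, and so $s\in\Sec_\sigma(Z^J)$. On our event, therefore,
\[
\dim\frac{\Sec_\sigma(Z^J,\beta)}{\Sec_\sigma(Z^J)}\le 1_{\sigma\notin J}\,\dim\frac{\Sec_\sigma(Z,\alpha)}{\Sec_\sigma(Z)}+t.
\]
Only $t\ge0$ depends on $I$. The inequality thus holds unconditionally with $t$ replaced by $2^C$ times its expectation over $I$. Sum over $\beta$ and take densities.
\end{proof}

\begin{thm}\label{thm:fold}
Let $w$ be rigid in $F$, let $m$ be large, and suppose that \eqref{eq:cheap} holds. For every $\eta\in(0,1]$ there are a subfield $\A_0\subseteq\D_0$ of dimension $\eta$ and an equivariant set $\Sigma$ of edges of density at most $C(\varepsilon+\eta)$, both defined over $X$ itself, such that
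\[
\dim\Big(\ell^2\A_0\cap\overline{\partial\,\ell^2(\D_1|_\Sigma)}\Big)\ge\eta-\varepsilon .
\]
\end{thm}

\begin{proof}
Let $Z_0=0$, and obtain $Z_{j+1}$ from $Z_j$ by folding at all sites. (In this paragraph and the next, subscripts on $Z$ count rounds.) These sheaves exhaust $\V$. To see this, write a vertex vector as $\partial y$ as in Proposition \ref{prop:V}(3). By induction on $j$, the coefficients of $y$ in the outermost $j$ layers of edges lie in $Z_j$. So $Z_{n_0+1}=\V$.

Since $a(\V)\ge1$, there is $i$ with $a(Z_i)<\eta\le a(Z_{i+1})$. As $X$ is nonatomic, we can label the sites equivariantly by numbers in $[0,1]$ with nonatomic distribution. If $J(t)$ is the set of sites with label at most $t$, then $a(Z_i^{J(t)})$ is continuous in $t$. Choose $J_i=J(t)$ so that it equals $\eta$, and put
\[
Z=Z_i^{J_i},\qquad\A=Z\cap\D .
\]
The sheaf $Z$ is null, has finite type, and is defined over $X$. For $j<i$ let $J_j$ be the set of all sites. Put $M_{-1}=0$ and, for $0\le j\le i$,
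\[
M_j=\sup\{h(Z_j^J):J\subseteq J_j\text{ equivariant over an extension of }X\}\le\dim\V_1<\infty .
\]
All the sheaves $Z_j^J$ here are null and have $a\le\eta$. A nonzero element of $\Sec_\sigma$ vanishes on no edge, so $\Lambda_{2\ell+1}(Z_0)=0$. Applying Lemma \ref{lem:round} to the previous round and then to the current one gives
\[
\Lambda_{2\ell+1}(Z_j)\le C(\eta+M_{j-1}),\qquad \Lambda_R(Z_j^J)\le C(\eta+M_{j-1}+M_j)\quad(J\subseteq J_j).
\]
By Lemma \ref{lem:closure},
\[
M_j\le C\varepsilon+\frac Cm\,(\eta+M_{j-1}+M_j).
\]
For $m\ge4C$, induction gives $M_j\le2C\varepsilon+\eta$ for all $j\le i$. Hence $\Lambda_R(Z)\le C(\varepsilon+\eta)$, and Lemma \ref{lem:closure} yields
\begin{equation}\label{eq:nu}
m\,\nu(Z)\le C(\varepsilon+\eta).
\end{equation}

From now on $Z_0,Z_1$ again denote the vertex and edge fields of $Z$. Call a cell \emph{exceptional} if $\Sec_\sigma(\overline Z)\ne\Sec_\sigma(Z)+\CC\one_\sigma$. Let $\Sigma$ consist of the edges of exceptional cells and the edges with $\A_e\ne0$. Its density is at most $m\ell\,\nu(Z)+k\eta$, which is at most $C(\varepsilon+\eta)$ by \eqref{eq:nu}.

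Consider the modules
\[
\mathcal N=\{z\in\ell^2Z_1:\partial z\in\ell^2\A_0\},\qquad
\mathcal P=\{(z,s)\in\mathcal N\oplus\ell^2\Lo: z-[s]\in\ell^2\D_1\}.
\]
Since $Z$ is null, $\partial\mathcal N$ is dense in $\ell^2\A_0$. The module $\mathcal P$ is the kernel of a map from $\mathcal N\oplus\ell^2\Lo$ to the cycles of $\V/\D$. So $\dim\mathcal P\ge\dim\mathcal N-\varepsilon$ by \eqref{eq:cycles}. The projection $\mathcal P\to\mathcal N$ is injective by Lemma \ref{lem:tri}. The vectors $\partial z$ with $(z,s)\in\mathcal P$ therefore span a closed submodule of $\ell^2\A_0$ of dimension at least $\eta-\varepsilon$. It remains to show that they lie in $\partial\,\ell^2(\D_1|_\Sigma)$.

Let $(z,s)\in\mathcal P$. Then $[s]\in\ell^2\overline Z_1$, so $s\in\ell^2\Sec(\overline Z)$ by Lemma \ref{lem:tri}. On each nonexceptional cell, add a multiple of $\one_\sigma$ to $s_\sigma$ to bring it into $\Sec_\sigma(Z)$. As $Z$ has finite type, the result $s'$ can be taken in $\ell^2\Sec$. The chain $y=z-[s']$ lies in $\ell^2\D_1$ and satisfies $\partial y=\partial z$. If $e$ lies on no exceptional cell, then $y_e\in Z_e\cap\D_e=\A_e$. So $y$ is supported on $\Sigma$.
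\end{proof}

\section{Applications to fixed price}

Theorem \ref{thm:fold} produces a sparse set of edges whose relations kill almost all of $\A_0$. By Lemma \ref{lem:sep}, such a set cannot be cut cheaply into finite pieces.

\begin{thm}\label{thm:rigid}
Let $w$ be rigid in $F$ and not a proper power. For all sufficiently large $m$, every thin action of $\langle S\mid w^m\rangle$ has cost strictly greater than $|S|-\frac1m$.
\end{thm}

\begin{proof}
Let $\rho$ be as in Lemma \ref{lem:sep}, and let $1/c$ be $\ell$ times the size of a ball of radius $\rho$ in $\G$. We will choose $\delta$ small and then $\eta$ small. Put $\varepsilon=c\eta/4$, suppose that \eqref{eq:cheap} holds, and take $\A_0$ and $\Sigma$ from Theorem \ref{thm:fold}.

The endpoints of the edges of $\Sigma$ have density at most $C\eta$. So if $\eta$ is small in terms of $\delta$, thinness gives an equivariant partition of $\Gamma$ into finite classes for which the edges of $\Sigma$ joining different classes have density at most $C\delta\eta$. Let $\varphi$ be the orthogonal projection on $\ell^2\D_0$ whose kernel is the sum, over the classes $Q$, of the kernels of the maps $\bigoplus_{x\in Q}\D_x\to D$.

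If $e$ lies within a class, then $\varphi\partial$ vanishes on $\D_e$. So $\varphi$ has rank at most $C\delta\eta$ on $\overline{\partial\,\ell^2(\D_1|_\Sigma)}$. By Theorem \ref{thm:fold}, it has rank at most $\varepsilon+C\delta\eta$ on $\ell^2\A_0$.

On the other hand, the support of $\A_0$ has density at least $\eta/\ell$. A maximal equivariant subset $A'$ of it with mutual distances greater than $\rho$ has density at least $c\eta$. By Lemma \ref{lem:sep}, $\varphi$ is injective on $\ell^2(\A_0|_{A'})$. Hence
\[
c\eta\le c\eta/4+C\delta\eta,
\]
which is false for $\delta=c/2C$. So the cost is at least $k-\frac1m+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct finitely generated subgroups $F=H_0>H_1>\dots>H_t$ containing $w$. Stop if $H_i=\langle w\rangle$ or if $w$ is rigid in $H_i$. Otherwise, if $w$ lies in a proper free factor of $H_i$, let $H_{i+1}$ be the smallest such factor. In the remaining case $H_i$ splits over an infinite cyclic group $\langle u\rangle$ with $w$ in a vertex group, and we let $H_{i+1}$ be that vertex group.

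The process stops. Indeed, if $w$ lies in no proper free factor of $H_i$, then the path spelling $w$ covers the Stallings graph of $H_i$, and there are only finitely many such subgroups.

The edge group of a splitting of a free group over $\Z$ lies in a proper free factor \cite{Sh,Sw}, and free factors are closed under taking roots. So in the last case of the construction, no nontrivial power of $u$ is conjugate in $H_i$ to a power of $w$. This has two consequences. First, at every step $w$ fixes a unique vertex of the Bass--Serre tree. Second, by Newman's theorem, the edge groups inject into $\Gamma_{i+1}:=H_{i+1}/\ncl{w^m}$ for large $m$.

Thus $\Gamma_i$ is an HNN extension of $\Gamma_{i+1}$, or an amalgam of $\Gamma_{i+1}$ with a free group, over a trivial or infinite cyclic group. For any free pmp action of $\Gamma=\Gamma_0$, Theorem \ref{thm:Ga} shows that $\mathcal C(\Gamma_i\acts X)-\rk H_i$ does not depend on $i$. That is,
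\begin{equation}\label{eq:excess}
\mathcal C(\Gamma\acts X)-|S|=\mathcal C(\Gamma_t\acts X)-\rk H_t .
\end{equation}
Choose $m_0$ so that this holds and, if $w$ is rigid in $H_t$, so that Theorem \ref{thm:rigid} applies to $\Gamma_t$.

Suppose that $w$ is rigid in some $H\le F$. If $H\le H_i$, then $H$ fixes a vertex of the Bass--Serre tree of $H_i$, necessarily the one fixed by $w$, and so $H\le H_{i+1}$. Hence $H\le H_t$. It follows that (3) holds if and only if $H_t=\langle w\rangle$.

If (3) holds, then $\Gamma_t=\Z/m\Z$, and (4) follows. Next, (4) implies (1) by Theorem \ref{thm:Ga}, and (1) implies (2) by \eqref{eq:PW}. Finally, suppose that (3) fails, so that $w$ is rigid in $H_t$. The Bernoulli action of $\Gamma$ restricts to the Bernoulli action of $\Gamma_t$. By Proposition \ref{prop:thin} and Theorem \ref{thm:rigid}, the right side of \eqref{eq:excess} exceeds $-\frac1m$ for this action. So (2) fails.
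\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Cashen and Manning \cite{CM} proved that a cyclically reduced word containing all reduced words of length three is rigid. Let $\Delta\le\Gamma$ have index $n$. Gaboriau's induction formula \cite{Ga00} gives
\[
\mathcal C(\Delta\acts X)-1=n\big(\mathcal C(\Gamma\acts X\times\Gamma/\Delta)-1\big)
\]
for every free pmp action $\Gamma\acts X$. For the Bernoulli action, the right side exceeds $n\beta_1^{(2)}(\Gamma)$ by Proposition \ref{prop:thin} and Theorem \ref{thm:rigid}. By \eqref{eq:PW}, its infimum over all $X$ is $n\beta_1^{(2)}(\Gamma)$. So $\Delta$ does not have fixed price. The last assertion holds because $\Gamma$ is hyperbolic by Newman's theorem and is virtually torsion-free \cite{FKS}.
\end{proof}

\begin{remark}\label{rmk:small}
Torsion is used to give each cell many top edges. The size of $m$ is used in Lemma \ref{lem:sep}, in Lemma \ref{lem:closure}, and in the recursion for $M_j$. We expect (1) and (4) of Theorem \ref{thm:main} to be equivalent, up to finite index, for all one-relator groups. The present argument does not prove this.
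\end{remark}

\end{document}
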